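\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{prop}{PROPOSITION}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\mb}[1]{\mathbf{#1}}
\newcommand{\hh}{\mathfrak h}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Light-Speed Singularities in Relativistic Fluids\\
and in Spherically Symmetric Plasmas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A smooth solution of a quasilinear hyperbolic system can come to an end in
two ways. Its derivatives may blow up while its values stay in a compact part
of the state space, as happens when a shock forms, or its values may run off
to the boundary of that space. For a relativistic fluid, part of this
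boundary consists of the states that move at the speed of light.

Breakdown as such has long been known. Adapting the averaged quantities of
Sideris \cite{S}, Guo and Tahvildar-Zadeh \cite{GT} proved that suitable large
disturbances of a quiet relativistic fluid cannot remain $C^1$. They did the
same for a spherically symmetric nonrelativistic plasma. Arguments of this
kind do not identify the singularity. Pan and Smoller \cite{PS}, who extended
the first of these results, listed three possibilities: a shock, a
concentration of mass, or a violation of the subluminal condition (see also
\cite{GrS}). Shocks were constructed by Christodoulou \cite{C}. Unbounded
densities were obtained by Shao, Wei and Zhang \cite{SWZ}, who found smooth
self-similar implosions for linear equations of state, following the
Newtonian constructions of Merle, Rapha\"el, Rodnianski and Szeftel
\cite{MRRS}; see also \cite{BCG,BC}. In these relativistic solutions the
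Lorentz factor stays bounded. To our knowledge it has remained open whether a
smooth flow with subluminal sound speed can reach the speed of light.

In this paper we show that it can. Theorem \ref{thm:fluid} gives $C^\infty$,
compactly supported disturbances of a quiet fluid whose first singularity is a
single point, at which both the density and the Lorentz factor become
infinite. It covers all the polytropic gases considered in \cite{GT} and all
the linear laws $p=\eta^2\rho$, $0<\eta<1$. Moreover, a fluid particle entering
the singularity can be made to follow asymptotically \emph{any} prescribed
curve of velocities. It may be accelerated to the speed of light, or its
velocity may have no limit at all. Theorem \ref{thm:plasma} gives a
light-speed singularity for the relativistic Euler--Maxwell system, at which
the electric field is infinite as well.

The hard step in \cite{MRRS,BCG,SWZ,BC} is to find exceptional similarity
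exponents for which the profile is smooth across its sonic cone. We do not use
such exponents. Profiles of finite regularity exist for a whole interval of
exponents (compare \cite{JT} in the Newtonian case). At one end of this
interval both their regularity and their largest Lorentz factor tend to
infinity. Cicortas, Rodnianski and Sandine \cite{CRS} have shown that Newtonian
profiles are unstable forward in time, in norms below a regularity threshold.
We prove that in such norms the relativistic profiles are stable
\emph{backward} in time. We then let the exponent drift slowly to the end of
the interval as the singularity is approached, while the rest frame drifts
along the prescribed curve. For every $m$, the resulting solution has $m$
derivatives close enough to the singular point, and so it is smooth by
propagation of regularity.

Our estimate at the sonic cone is the red-shift argument of Dafermos and
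Rodnianski \cite{DR}, run backward in the spirit of \cite{DHR}. Slow drift
along a family of special solutions is familiar from parabolic equations
\cite{PY}. Apart from classical tools, such as the local theory of hyperbolic
systems \cite{M}, the proofs are self-contained.

\section{Relativistic Fluids}

Let $g=\mathrm{diag}(-1,1,1,1)$ be the Minkowski metric in coordinates
$(t,\mb x)$, let $r=|\mb x|$, and let $O$ be the origin of spacetime. An
isentropic perfect fluid is described by its number density $n$ and its
future-directed four-velocity $u=(u^0,\mb u)$, with $g(u,u)=-1$. Its ordinary
velocity is $\mb v=\mb u/u^0$. The equation of state $\rho=\rho(n)$ determines
the enthalpy $h=\rho'(n)$ and the pressure $p=nh-\rho$. The equations of motion
are
\begin{equation}\label{euler}
\p_\mu(nu^\mu)=0,\qquad u^\mu\p_\mu(hu_\nu)+\p_\nu h=0 .
\end{equation}
We make two assumptions on the equation of state.
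\begin{itemize}
\item[\bf(A1)] $n$ is a smooth positive function of $h\in(h_0,\infty)$, where
$h_0\ge0$, and $\ell(h):=hn'(h)/n(h)>1$.
\item[\bf(A2)] There is $\eta\in(0,1)$ such that $\ell(Kh)\to\eta^{-2}$ in
$C^\infty_{\rm loc}(0,\infty)$ as $K\to\infty$.
\end{itemize}
Since $dp/d\rho=1/\ell$, these say that sound is slower than light and that its
speed tends to $\eta$ at high density. For $p=\eta^2\rho$ we have
$\ell\equiv\eta^{-2}$. For a polytropic gas,
\[
\rho=n+\frac{K}{\gamma-1}n^\gamma,\quad 1<\gamma<2,\qquad
\ell(h)=\frac{h}{(\gamma-1)(h-1)},
\]
so both assumptions hold with $\eta^2=\gamma-1$.

If $hu_\mu=\p_\mu\phi$, the second equation in \eqref{euler} holds identically
and the first becomes
\begin{equation}\label{pot}
\p_\mu\Big(\frac nh\,\p^\mu\phi\Big)=0,\qquad h^2=-\p_\mu\phi\,\p^\mu\phi .
\end{equation}
The linearization of \eqref{pot} is the wave operator
\begin{equation}\label{lin}
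\dot\phi\mapsto\p_\mu\Big(\frac nh\big(g^{\mu\nu}-(\ell-1)u^\mu u^\nu\big)
\p_\nu\dot\phi\Big).
\end{equation}
From now on the words timelike, null and spacelike refer to this acoustic
operator.

We begin with the self-similar solutions for the limiting equation of state
$n=h^{1/\eta^2}$. Put
\[
\beta_*=\frac{2\eta^2}{1+\eta}\in(\eta^2,1).
\]
The ordinary differential equation below, its solution near the axis, and the
endpoint $\beta_*$ appear, in other variables, in \cite{SWZ}.

\begin{prop}\label{prop:profile}
Let $n=h^{1/\eta^2}$. For every $\beta<\beta_*$ close enough to $\beta_*$,
equation \eqref{pot} has a spherically symmetric solution $\Phi_\beta$,
homogeneous of degree $\lambda=1-\beta$, on a cone
$\{t\le\xi_1r\}\setminus\{O\}$. Here $\xi_1>1$, locally uniformly in $\beta$.
These solutions have the following properties.
\begin{itemize}
\item[\rm(a)] Given $M$, for all $\beta$ close enough to $\beta_*$ the function
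$\Phi_\beta$ is of class $C^M$ and depends continuously on $\beta$ in
$C^M_{\rm loc}$.
\item[\rm(b)] With $\xi=t/r$ we have $u(\xi)>0$. There is $c>1$ such that the
cones $\xi=\mathrm{const}$ are timelike for $\xi<-c$ and spacelike for
$\xi>-c$. Inside the past light cone of $O$ we have $\Phi_\beta>0$.
\item[\rm(c)] The equation of the ingoing radial sound rays, linearized at the
sonic cone $\xi=-c$, is $d(\xi+c)/d\log|t|=-\kappa(\xi+c)$ with $\kappa>0$. As
$\beta\to\beta_*$ we have $\kappa\to0$, and $|\mb v|\to1$ on the sonic cone.
\item[\rm(d)] Near the axis,
$\mb v=\frac{\beta}{3\eta^2}\frac{\mb x}{t}+O(|\mb x/t|^3)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $u=\cosh\alpha\,\p_t+\sinh\alpha\,\p_r$ and
$u_*=\sinh\alpha\,\p_t+\cosh\alpha\,\p_r$, with $\alpha=\alpha(\xi)$. The
conditions $d(hu_\mu dx^\mu)=0$ and $\p_\mu(nu^\mu)=0$ read
\begin{equation}\label{radial}
u_*(\log h)=-u(\alpha),\qquad
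u(\log h)=-\eta^2\Big(u_*(\alpha)+\frac2r\sinh\alpha\Big).
\end{equation}
Set $P=\sinh\alpha-\xi\cosh\alpha$ and $Q=\cosh\alpha-\xi\sinh\alpha$. Then
\[
u(\xi)=Q/r,\qquad u_*(\xi)=P/r,\qquad S:=t\p_t+r\p_r=r(Qu_*-Pu).
\]
The homogeneity condition $S(\log h)=-\beta$ therefore becomes
\begin{equation}\label{ode}
(Q^2-\eta^2P^2)\,\alpha'=\beta+2\eta^2P\sinh\alpha .
\end{equation}
Conversely, suppose $\alpha\in C^M$ solves \eqref{ode}. The right sides of
\eqref{radial} then define a one-form of the type $-\beta\,dr/r+f(\xi)d\xi$,
which is closed. This gives $h\in C^M$, which we normalize by $h=1$ at
$(t,r)=(0,1)$. The function $\Phi_\beta=h\,g(u,S)/\lambda=hrP/\lambda$ is a
potential for $hu_\mu$. If $\alpha$ is an odd analytic function of $r/t$ near
the axis, then $u$, $h$ and $\Phi_\beta$ are smooth there. It remains to solve
\eqref{ode}.

\emph{The axis.} For $\xi<-1$ put $\xi=-\coth\chi$, $\theta=\alpha+\chi$ and
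$q=\tanh\theta$. Then $P=\cosh\theta/\sinh\chi>0$ and $Q=qP$, and \eqref{ode}
becomes
\begin{equation}\label{ode2}
(q^2-\eta^2)(\theta_\chi-1)=\beta(1-q^2)+2\eta^2(q\coth\chi-1).
\end{equation}
For $b=\theta/\chi$ this is a Briot--Bouquet equation,
$\chi b_\chi=3-\beta\eta^{-2}-3b+O(\chi^2)$, whose right side is analytic in
$(\chi^2,b,\beta)$. It has a unique solution analytic in $\chi^2$. This solution
is analytic in $\beta$, and $b(0)=1-\beta/(3\eta^2)>1/3$. We take it near the
axis, which gives (d).

\emph{The sonic cone.} Define $c$ by $\beta(1-\eta^2)+2\eta^2(\eta c-1)=0$, so
that $c\downarrow1$ as $\beta\uparrow\beta_*$. Put $\tau=\xi+c$ and
$q=\eta+\tau\sigma$. Then \eqref{ode2} reads
\begin{equation}\label{ode3}
\theta_\chi=1-\beta+\frac{2\eta^2}{\eta+q}\Big(c-\frac q\sigma\Big).
\end{equation}
Since $(1-q^2)\theta_\chi=(\xi^2-1)(\sigma+\tau\sigma')$, this is the same as
\begin{equation}\label{ode4}
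(\xi^2-1)\,\tau\sigma'=K_1(q)-(c^2-1)\sigma-\frac{K_2(q)}{\sigma},
\end{equation}
where
\[
K_1=(1-\beta)(1-q^2)+\frac{2c(1-\eta^2)q^2}{\eta+q},\qquad
K_2=\frac{2\eta^2q(1-q^2)}{\eta+q}+(q-\eta)^2 .
\]
For $0\le q\le1$, both $K_1$ and $K_2$ lie between positive constants
independent of $\beta\in[0,\beta_*]$. Hence there are fixed numbers
$0<\sigma_-<1<\sigma_+$ such that, for $\beta$ near $\beta_*$, the right side
of \eqref{ode4} is negative when $0<\sigma\le\sigma_-$ and positive when
$\sigma=\sigma_+$. As $|\tau|$ decreases, a solution that starts in
$(0,\sigma_+]$ therefore stays in a compact part of that interval, as long as
$0\le q\le1$.

The solution issuing from the axis starts with $q$ and $\sigma$ small and
positive. By \eqref{ode3}, $q$ cannot return to zero, and $q<\eta$ because
$\sigma>0$. This solution thus exists for all $\tau<0$. For $\tau>0$ we take the
solution with $\sigma=\sigma_+$ at $\tau_1=(c-1)/2$. If $\beta$ is near
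$\beta_*$, it exists on $(0,\tau_1]$ and satisfies $\eta<q\le(1+\eta)/2$ there.

Write \eqref{ode4} as $\tau\sigma'=f(\tau,\sigma)$. Then
$f(0,\sigma)=-(\sigma-\sigma_1)(\sigma-\sigma_2)/\sigma$, where
\[
\sigma_-<\sigma_1<\sigma_+<\sigma_2,\qquad
\sigma_1\sigma_2=\frac{K_2(\eta)}{c^2-1}.
\]
On $(0,\sigma_+]$ the function $f(0,\cdot)$ has the sign of $\sigma-\sigma_1$.
Hence $\sigma\to\sigma_1$ as $\tau\to0$ from either side, locally uniformly in
$\beta$. Furthermore $f_\sigma(0,\sigma_1)=\sigma_2/\sigma_1-1\to\infty$ as
$\beta\to\beta_*$.

Once this number exceeds $M+1$, there is a unique polynomial $\pi$ of degree at
most $M$ with $\pi(0)=\sigma_1$ and $\tau\pi'-f(\tau,\pi)=O(\tau^{M+1})$. The
difference $\delta=\sigma-\pi$ satisfies
\[
\tau\delta'=\delta f_1(\tau,\delta)+\tau^{M+1}f_2(\tau),
\]
with $f_1,f_2$ analytic and $f_1(0,0)>M+1$. Integrating toward $\tau=0$ gives
$\delta=O(|\tau|^{M+1})$. Differentiating the equation gives the same bound for
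each $(\tau\p_\tau)^j\delta$. Thus $\sigma$ is bounded in $C^{M,1}$ across
$\tau=0$, locally uniformly in $\beta$. It depends continuously on $\beta$ for
$\tau\ne0$, and hence it does so in $C^M$.

Along ingoing sound rays,
$d\chi/d\log\sqrt{t^2-r^2}=-\tanh(\theta-\tanh^{-1}\eta)$. It follows that
\[
\kappa=\theta_\chi\big|_{\tau=0}=\frac{(c^2-1)\sigma_1}{1-\eta^2}\to0 .
\]
Also $\alpha(-c)=\tanh^{-1}\eta-\coth^{-1}c\to-\infty$. This proves (c).

\emph{The light cones.} Let $\chi_1$ correspond to $\tau_1$. For $\chi>\chi_1$
we have $\sigma\ge\sigma_+>1$, so \eqref{ode3} gives
$1-\beta\le\theta_\chi\le C$. Inserting this in \eqref{ode2} for
$\chi\ge\chi_1+1$, we find
\[
|\alpha_\chi|\le Ce^{-2(1-\beta)(\chi-\chi_1)}\qquad(\chi\ge\chi_1),
\]
with $C$ independent of $\beta$. So $\alpha$ has a finite limit at $\xi=-1$,
continuous in $\beta$, and $\alpha(-1)\le C-\chi_1\to-\infty$ as
$\beta\to\beta_*$.

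For $|\xi|\le1$ we have $Q>0$ and $Q\ge|P|$, so \eqref{ode} is regular there as
long as $\alpha$ is bounded. Now put $\xi=\tanh\chi$ and $\theta=\alpha-\chi$.
Equation \eqref{ode} becomes
\[
\Delta(\theta)\,\alpha_\chi=\beta+2\eta^2\,
\frac{\sinh\theta\sinh\alpha}{\cosh\chi},\qquad
\Delta(\theta)=1+(1-\eta^2)\sinh^2\theta .
\]
In particular $\alpha_\chi$ is bounded. On an interval where
$\alpha\theta\le0$ we have $\alpha_\chi\le\beta/\Delta$ and
$\theta_\chi\le\beta-1$. On such an interval $\alpha$ increases by at most
\[
C_*=\frac{\beta_*}{1-\beta_*}\int_\RR\frac{d\theta}{\Delta(\theta)}.
\]
Take $\beta$ so close to $\beta_*$ that $\alpha(-1)<-C_*$. Then $\theta$, which
starts from $+\infty$, reaches zero while $\alpha$ is still negative.
Afterwards $\theta<0$, because $\theta_\chi=\beta-1$ at every zero of $\theta$.
From then on $\alpha$ is increasing wherever it is negative, and it cannot
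exceed $C_*$. Hence $\alpha$ is bounded, and it extends beyond $\xi=1$, with
continuous dependence on $\beta$. This proves (a).

Finally, the acoustic square of $d\xi$ is a positive multiple of
$\eta^2P^2-Q^2$. By construction this has the sign of $-\tau$, and $Q>0$,
provided $\xi_1$ is close to $1$. This gives (b).
\end{proof}

We next introduce coordinates adapted to $\Phi_\beta$. Let $B$ be the closed
unit ball of $\RR^3$, write $z=|y|$ for $y\in B$, and set
\[
(t,\mb x)=e^sY(y),\qquad Y(y)=\big(k\sqrt{1+R^2z^2}-2k,\;Ry\big).
\]
Then $\xi$ is a strictly increasing function of $z$, which starts from
$-\infty$ and stays below $k$. The map $(s,y)\mapsto e^sY(y)$ is an embedding
of $\RR\times B$.

We take $k\in(1,\xi_1)$ so close to $1$ that all sound rays of $\Phi_\beta$
have speed less than $1/k$. The slices $s=\mathrm{const}$ have slope less than
$k$, so they are spacelike. We take $R$ so large that $\xi>1$ for $z\ge1/4$.
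The sonic cone is then a cylinder $z=z_*<1/4$. Note that $s$ increases toward
the \emph{past}, and that $O$ corresponds to $s=-\infty$.

Put
\[
\omega=4-\beta(1+\eta^{-2})>2,\qquad \vartheta=\omega/2-\lambda>0 .
\]
After multiplication by the Jacobian, the operator \eqref{lin} at $\Phi_\beta$
becomes $\p_\mu(e^{2\vartheta s}G^{\mu\nu}(y)\p_\nu\dot\phi)$, with indices now
referring to $(s,y)$. We measure $\dot\phi$ against $\Phi_\beta$ by writing
$\dot\phi=e^{\lambda s}\psi$, and define
\[
\cL\psi=e^{-(2\vartheta+\lambda)s}\,
\p_\mu\big(e^{2\vartheta s}G^{\mu\nu}\p_\nu(e^{\lambda s}\psi)\big).
\]
In polar coordinates,
\begin{equation}\label{polar}
\cL=-G_0\p_s^2+2G_1\p_s\p_z+G_2\p_z^2+z^{-2}G_3\Delta_{S^2}
+b_2\p_z+b_1\p_s+b_0 ,
\end{equation}
where the coefficients depend only on $z$, and $b_2=\omega G_1+G_2'+2G_2/z$.

We have $G_0,G_3>0$, and $G_2$ has the sign of $z_*-z$. For $z\ge z_*$ the
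covectors $ds$ and $-dz$ lie in the same half of the causal cone, so $G_1>0$
there. Near $z_*$ the ingoing rays satisfy $dz/ds=G_2/(2G_1)+O(G_2^2)$, whence
\begin{equation}\label{kappa}
G_2'(z_*)=-2\kappa\,G_1(z_*).
\end{equation}
Our norms include derivatives in $s$:
\[
\|\psi(s)\|_m^2=\sum_{|I|\le m}\int_B|\p_{s,y}^I\psi(s,y)|^2\,dy .
\]

\begin{prop}\label{prop:stable}
Let $m\ge5$, and let $\beta$ be so close to $\beta_*$ that $2m\kappa\le1$ and
Proposition \ref{prop:profile}{\rm(a)} holds with $M=m+3$. There is a constant
$C$, locally uniform in $(\beta,k,R)$, with the following property. Suppose
that $\psi$ is smooth on $[s',s]\times B$, vanishes for $z\ge3/4$, and solves
\[
\cL\psi+H^{\mu\nu}\p_\mu\p_\nu\psi=f,\qquad \sup_{[s',s]}\|H\|_{m-1}\le1/C .
\]
Then
\begin{equation}\label{decay}
\|\psi(s)\|_m\le Ce^{-(s-s')/C}\|\psi(s')\|_m+C\sup_{[s',s]}\|f\|_{m-1}.
\end{equation}
\end{prop}

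\begin{proof}
Assume first that $H=0$ and $f=0$. For two functions of $s$, write $E\succ N$
if both $E\ge N$ and $dE/ds\le-N$. This relation is preserved by linear
combinations with positive coefficients. We will find a quadratic functional
$E$ with $|E|\le C\|\psi\|_m^2$ and $E\succ\|\psi\|_m^2$.

By \eqref{kappa}, for $1\le j\le m$ we have at $z=z_*$
\[
b_2+(j-\tfrac32)G_2'=\big(\omega-(2j-1)\kappa\big)G_1>G_1>0 .
\]
Fix a shell $\Sigma=\{|z-z_*|\le2\ve_0\}$, inside the past light cone and away
from the axis, on which
\begin{equation}\label{margin}
b_2+(j-\tfrac32)G_2'\ge G_1>0\qquad(1\le j\le m).
\end{equation}
Let $Z$ stand for $\p_s$ or any of the three rotation fields. These commute
with $\cL$. For $0\le j\le m$ put
\[
N_j=\sum_{|I|\le m-j}\int_\Sigma|\p_z^jZ^I\psi|^2 .
\]
Let $N_{\rm in}$ and $N_{\rm out}$ be the parts of $\|\psi\|_m^2$ that come from
$z\le z_*-\ve_0$ and from $z\ge z_*+\ve$ respectively, where $0<\ve<\ve_0$ will
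be chosen later. Then $\|\psi\|_m^2$ is comparable to
$N_{\rm in}+N_{\rm out}+\sum N_j$. Constants are independent of $\ve$ unless
marked otherwise.

\emph{Near the sonic cone.} Let $\psi_j=\p_z^{j-1}Z^I\psi$, with $j\ge1$ and
$|I|\le m-j$. Differentiating \eqref{polar} gives
\[
\cL\psi_j+(j-1)G_2'\,\p_z\psi_j
=O\Big(\sum_{i<j,\ |J|\le m-i}|\p_z^iZ^J\psi|\Big).
\]
Let $\zeta(z)\ge0$ be a cutoff supported in $\Sigma$ and equal to $1$ for
$|z-z_*|\le\ve_0$. Multiply by $\zeta\,\p_z\psi_j$ and integrate by parts with
respect to $dz$ and the measure of $S^2$. With
$N_{<j}=N_{\rm in}+N_{\rm out}+N_0+\dots+N_{j-1}$, the result is
\begin{multline*}
\frac d{ds}\int\zeta\big(G_1(\p_z\psi_j)^2-G_0\,\p_s\psi_j\,\p_z\psi_j\big)
+\int\zeta\big(b_2+(j-\tfrac32)G_2'\big)(\p_z\psi_j)^2\\
\le CN_{<j}+C(N_jN_{<j})^{1/2}.
\end{multline*}
Sum over $I$, and use \eqref{margin} and Young's inequality. A multiple $E_j$
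of the differentiated quantity then satisfies $E_j\succ N_j-CN_{<j}$. Combining
$E_1,\dots,E_m$ with rapidly decreasing weights, we obtain
\begin{equation}\label{Eson}
E_{\rm son}\succ\|\psi\|_m^2-C(N_{\rm in}+N_0+N_{\rm out}).
\end{equation}

\emph{The interior.} The function $\Phi_\beta$ is annihilated by \eqref{lin},
since it yields the conserved current $\eta^{-2}nu^\mu$. Its gradient is
timelike. Hence \eqref{lin} is negative on the convex function
$\Phi_\beta^{-\vartheta/\lambda}=e^{-\vartheta s}\varpi(y)$ of $\Phi_\beta$,
which is defined inside the past light cone. Writing $\psi=\varpi\varphi$,
$D_s=\p_s+\omega/2$ and $D_i=\p_{y^i}$, we therefore have
\[
\varpi\cL\psi=D_\mu(\varpi^2G^{\mu\nu}D_\nu\varphi)-W\varphi ,
\]
where
\[
W=W(y)=-e^{-\vartheta s}\varpi\,
\p_\mu\big(e^{2\vartheta s}G^{\mu\nu}\p_\nu(e^{-\vartheta s}\varpi)\big)>0 .
\]
Multiplying by $-2D_s\varphi$ gives
\begin{gather*}
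(\p_s+\omega)\mathfrak e[\psi]
=2\p_i\big(\varpi^2G^{i\nu}D_\nu\varphi\,D_s\varphi\big),\\
\mathfrak e[\psi]=\varpi^2\big(G_0(D_s\varphi)^2
+G^{ij}\p_i\varphi\,\p_j\varphi\big)+W\varphi^2 .
\end{gather*}
Let $0\le\zeta_\ve\le1$ be a cutoff equal to $1$ for $z\le z_*+\ve$ and to $0$
for $z\ge z_*+2\ve$. Put
$K=\sum_{|I|\le m-1}\int\zeta_\ve\,\mathfrak e[Z^I\psi]\,dy$. Then
$dK/ds\le-\omega K+C_\ve N_{\rm out}$.

The only term of $K$ that can be negative is $\varpi^2G_2(\p_z\varphi)^2$ for
$z>z_*$, and $G_2\ge-C\ve$ on the support of $\zeta_\ve$. The other terms
control $Z^I\psi$ for $|I|\le m$ on $z\le z_*+\ve$. They also control
$\nabla_y\p_s^i\psi$ for $i\le m-1$ on $z\le z_*-\ve_0/2$. On this last ball
$G^{ij}$ is positive definite. Interior elliptic estimates for $\p_s^i\psi$,
taken in the order $i=m-2,\dots,0$ on slightly shrinking balls, then control
$N_{\rm in}$. Thus a multiple of $K$ satisfies
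\begin{equation}\label{Ein}
E_{\rm in}\succ N_{\rm in}+N_0-C\ve\|\psi\|_m^2-C_\ve N_{\rm out}.
\end{equation}

\emph{The exterior.} Fix an $s$-independent timelike vector field $X$ with
$X(s)>0$. Let $J$ be the sum of $\psi^2X$ and of the usual energy currents, with
multiplier $X$, of the functions $\p^I\psi$ with $|I|\le m-1$. Then $J^s$ is
comparable to $\sum_{|I|\le m}|\p^I\psi|^2$, and $|\p_\mu J^\mu|\le CJ^s$.

For $z\ge z_*+\ve$, the covectors $ds$ and $-dz$ are timelike with the same
orientation, so $J^z\le-J^s/C_\ve$. The flux through $z=z_*+\ve$ therefore has
the favorable sign, and for $\Gamma>0$
\[
\frac d{ds}\int_{z\ge z_*+\ve}e^{\Gamma z}J^s
\le\Big(C-\frac\Gamma{C_\ve}\Big)\int_{z\ge z_*+\ve}e^{\Gamma z}J^s .
\]
Taking $\Gamma$ large yields a functional $E_{\rm out}\succ N_{\rm out}$.

We now add a large multiple of \eqref{Ein} to \eqref{Eson}, then choose $\ve$
small, and finally add a large multiple of $E_{\rm out}$. This produces $E$.

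\emph{General $H$ and $f$.} Let $\delta=\sup\|H\|_{m-1}$. Sobolev's inequality
gives
\[
|H|+|\p H|\le C\delta,\qquad
\|[\p^I,H]\p^2\psi\|_0\le C\delta\|\psi\|_m\quad(|I|\le m-1).
\]
Each identity above came from multiplying the equation for a derivative
$\tilde\psi$ of $\psi$, of order at most $m-1$, by a first-order expression in
$\tilde\psi$. After an integration by parts, the new term
$H^{\mu\nu}\p_\mu\p_\nu\tilde\psi$ changes the functional, and the bound for its
derivative, by $O(\delta)\|\psi\|_m^2$. For small $\delta$ it does not change
the sign of the flux through $z=z_*+\ve$. The elliptic estimates acquire an
error $C\delta^2\|\psi\|_m^2+C\|f\|_{m-2}^2$. For small $\delta$ the modified
functional thus satisfies
\[
\tfrac12\|\psi\|_m^2-C\|f\|_{m-1}^2\le E\le C\|\psi\|_m^2,\qquad
\frac{dE}{ds}\le-\tfrac12\|\psi\|_m^2+C\|f\|_{m-1}^2 .
\]
Gronwall's inequality gives \eqref{decay}. All the choices made are locally
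uniform in $(\beta,k,R)$.
\end{proof}

We now let the profile drift. Let $\mb V(a)$, $a\ge5$, be any smooth curve in
the open unit ball of $\RR^3$. Let $U(a)$ be the corresponding four-velocity,
and let $\Lambda(a)$ be the boost that takes $\p_t$ to $U(a)$. Choose a smooth
increasing function $\beta(a)\to\beta_*$, with $\beta(5)>\eta^2$, such that
Proposition \ref{prop:stable} applies with index $m$ whenever $a\ge m$. Choose
admissible $k$ and $R$ as smooth functions of $a$, and call the resulting map
$Y_a$. From here on, $C_m$ denotes constants that depend only on $m$, on these
choices and on the equation of state.

The construction involves small numbers $\delta_m$, smaller numbers
$\epsilon_m$ $(m\ge5)$, and large numbers $L_m$ $(m\ge4)$, chosen in this order.
Given the $\epsilon_m$, mollification and a partition of unity in $a$ provide a
\emph{smooth} function $\Psi(a,y)$, radial in $y$, with
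\begin{equation}\label{Psi}
\|\Psi(a,\cdot)-\Phi_{\beta(a)}\circ Y_a\|_{C^{m+2}(B)}\le\epsilon_m
\qquad(m\le a\le m+1).
\end{equation}
Given the $L_m$, put
\[
s_m=-(L_4+\dots+L_{m-1}),\qquad I_m=[s_{m+1},s_m]\qquad(m\ge5).
\]
Fix a smooth nondecreasing function $\iota$ on $[0,1]$ that equals $0$ near $0$
and $1$ near $1$. On $I_m$ let $a(s)=m+\iota((s_m-s)/L_m)$. Then $a(s)\to\infty$
as $s\to-\infty$, and $\beta$, $\lambda$, $\Psi$ become functions of $s$.

Define an amplitude $\hh(s)$ by $\hh'=-\beta\hh$ and
$\hh(s_5)=e^{\beta(5)|s_5|}$. Then
\begin{equation}\label{amp}
e^{\beta(5)|s|}\le\hh(s)\le e^{\beta_*|s|}.
\end{equation}
On $I_m$ we have $|s|\ge L_{m-1}$, and all derivatives of $a$ are $O(1/L_m)$.
Every requirement that we impose on $I_m$ will hold once $L_{m-1}$ and $L_m$ are
large enough. Each $L_m$ is thus subject to finitely many lower bounds.

On $(-\infty,s_5]\times B$ consider
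\[
\cX(s,y)=e^s\Lambda(a(s))Y_{a(s)}(y),\qquad \hat g=e^{-2s}\cX^*g .
\]
On an interval of fixed length in $I_m\cup I_{m-1}$, the map $\cX$ is, after
rescaling, as close in $C^1$ as we wish to the embedding obtained by freezing
$a$. If $\cX(s,y)=\cX(s',y')$ with $s'\le s$ and $s'\in I_m$, then comparing
Euclidean lengths gives $s-s'\le C_m$. Hence $\cX$ is an injective immersion
when the $L_m$ are large. Since $|\cX|\le C_me^s$ on $I_m$, we may also assume
that $\cX\to O$ as $s\to-\infty$. So $\cX$ is a proper embedding into
$\RR^{1+3}\setminus\{O\}$.

For small $r_0$, the connected set
\[
\mathcal U=\{t\le0,\ 0<t^2+r^2<r_0^2\}
\]
misses the image of $\{s=s_5\}$. It also misses the image of $\{z=1/4\}$, which
lies inside the future light cone of $O$. It contains $\cX(s,0)$ for very
negative $s$. Consequently
\begin{equation}\label{cover}
\mathcal U\subset\cX(\{s<s_5,\ z<1/4\}).
\end{equation}

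We look for a flow with $hu_\mu dx^\mu=d\phi-A$, where
\[
\phi=e^s\hh\,(\Psi+\psi),\qquad A=e^s\hh\,\hat A .
\]
The given one-form $\hat A$ will be needed only in the next section. Thus
$d\phi-A=e^s\hh\,w$ and $h=\hh\hat h$, with
\[
w=d(\Psi+\psi)+\lambda(\Psi+\psi)\,ds-\hat A,\qquad \hat h^2=-w_\mu w^\mu ,
\]
where indices are raised with $\hat g$. The equation $\p_\mu(nu^\mu)=0$ is
equivalent to the vanishing of
\begin{multline*}
\cN(\psi,\hat A)=|\det\hat g|^{1/2}\,\hat h^{\eta^{-2}-1}
\Big\{\mathrm{div}_{\hat g}w+(3-\beta)w^s\\
+\big(\ell(\hh\hat h)-1\big)\big(w^\mu\p_\mu\log\hat h-\beta w^s\big)\Big\}.
\end{multline*}
Let $\zeta_0(z)$ be a cutoff equal to $0$ for $z\le1/2$ and to $1$ for
$z\ge3/4$. We solve
\begin{equation}\label{cut}
\cN(\psi,\hat A)=\zeta_0\,\cN(0,0),\qquad
\psi=\p_s\psi=0\ \text{ at }s=s_N .
\end{equation}

\begin{prop}\label{prop:drift}
Numbers $\delta_m>0$, as small as we please, and then
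$0<\epsilon_m\le\delta_m$, can be chosen so that the following holds whenever
the $L_m$ are large enough. Let $N\ge6$. Let $\hat A$ be smooth on
$[s_N,s_5]\times B$ and supported in $z\le1/2$, with
\begin{equation}\label{Asmall}
\|\hat A\|_m\le\epsilon_m\ \text{ on }I_m\qquad(5\le m<N).
\end{equation}
Then \eqref{cut} has a unique smooth solution on $[s_N,s_5]\times B$ that
vanishes for $z\ge3/4$, and
\begin{equation}\label{small}
\|\psi\|_m\le C_m\delta_m\ \text{ on }I_m\qquad(5\le m<N).
\end{equation}
Moreover, for $j\ge6$ and $s\ge\bar s_j:=s_{\min(j,N)}$,
\begin{equation}\label{tame}
\|\psi(s)\|_j\le D_j\Big(1+\int_{\bar s_j}^s\|\hat A\|_j\Big).
\end{equation}
Once the three sequences are fixed, $D_j$ depends only on $j$, on $\bar s_j$,
and on a bound for $\|\hat A\|_{j-1}$ on $[\bar s_j,s_5]$.
\end{prop}

\begin{proof}
Consider a subinterval of $I_m$ of length at most $2l_m$, where $l_m$ is fixed
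below. Let $a_0$ be a value of $a$ on it. Suppose for a moment that
$a\equiv a_0$, $\ell\equiv\eta^{-2}$, $\Psi=\Phi_{\beta(a_0)}\circ Y_{a_0}$ and
$\hat A=0$. Then $\cN$ vanishes at $\psi=0$, and its linearization there is the
operator $\cL$ belonging to $a_0$.

The true $\hat g$, $\beta$, $\Psi$ and $\ell(\hh\,\cdot)$ differ from these
frozen quantities by at most $2\epsilon_m$ in $C^{m+2}$, once $L_{m-1}$ and
$L_m$ are large. This follows from \eqref{Psi}, \eqref{amp} and {\bf(A2)}. Now
$\cN$ is affine in $\p^2\psi$ and $\p\hat A$, with coefficients that are smooth
in $(\psi,\p\psi,\hat A)$, and $\|\cdot\|_{m-1}$ is an algebra norm. So, as long
as $\|\psi\|_m+\epsilon_m\le1/C_m$, equation \eqref{cut} has the form
$\cL\psi+H^{\mu\nu}\p_\mu\p_\nu\psi=f$ with
\begin{equation}\label{Hf}
\|H\|_{m-1}\le C_m(\|\psi\|_m+\epsilon_m),\qquad
\|f\|_{m-1}\le C_m(\|\psi\|_m^2+\epsilon_m).
\end{equation}

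In particular, \eqref{cut} is a quasilinear wave equation with smooth
coefficients, and the slices are spacelike for it. For $z\ge3/4$ it is solved
by $\psi=0$, and there all characteristics run toward smaller $z$ as $s$
increases. Hence it has a unique smooth local solution that vanishes for
$z\ge3/4$. This solution continues as long as $\|\psi\|_m$ stays small.

Let $C_m\ge1$ serve both in \eqref{Hf} and in Proposition \ref{prop:stable}, for
all $a_0\in[m,m+1]$. Choose $l_m$ with $C_me^{-l_m/C_m}\le1/2$, and divide
$I_m$ into intervals of length between $l_m$ and $2l_m$. Suppose that
$\|\psi(s')\|_m\le\delta_m$ at the left end $s'$ of one of them. While
$\|\psi\|_m\le2C_m\delta_m$, estimate \eqref{decay} gives
\[
\|\psi(s)\|_m\le C_me^{-(s-s')/C_m}\delta_m
+C_m^2(4C_m^2\delta_m^2+\epsilon_m).
\]
If $\delta_m$ and $\epsilon_m/\delta_m$ are small, the last term is at most
$\delta_m/2$. By continuity the bound $2C_m\delta_m$ then holds on the whole
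interval, and $\|\psi\|_m\le\delta_m$ at its right end.

We take $\delta_m$ decreasing in $m$. The estimate then passes from $I_{m+1}$ to
$I_m$, because
$\|\psi(s_{m+1})\|_m\le\|\psi(s_{m+1})\|_{m+1}\le\delta_{m+1}\le\delta_m$. To
start at $s=s_N$, with $m=N-1$, compute the $s$-derivatives of $\psi$
successively from the equation. This gives
$\|\psi(s_N)\|_m\le C_m\epsilon_m\le\delta_m$, and \eqref{small} follows.

We prove \eqref{tame} by induction on $j$. By \eqref{small} and the inductive
hypothesis, $\|\psi\|_{j-1}$ is bounded on $[\bar s_j,s_5]$. The norm
$\|\psi(\bar s_j)\|_j$ is bounded by \eqref{small} if $j<N$, and by the equation
and the Cauchy data if $j\ge N$. Differentiate \eqref{cut} up to $j-1$ times.
The commutators and source terms are bounded in $L^2$ by a constant times
$1+\|\psi\|_j+\|\hat A\|_j$. The ordinary energy inequality on the compact
interval $[\bar s_j,s_5]$ gives \eqref{tame}.
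\end{proof}

Now take $\hat A=0$ and let $N\to\infty$. For each $j$, the norm $\|\psi\|_j$ is
bounded for $s\le s_j$ by \eqref{small}, and for $s\ge s_j$ by \eqref{tame}.
These bounds are independent of $N>j$. A subsequence therefore converges in
$C^\infty_{\rm loc}$ on the whole half-cylinder. By \eqref{cover}, the limit
gives a $C^\infty$ solution $\phi$ of \eqref{pot} in a neighborhood of
$\mathcal U$.

By \eqref{small}, for $s\in I_m$ the values of $h/\hh$ and $\Lambda(a)^{-1}u$ at
$\cX(s,y)$ differ by at most $C_m\delta_m$ from the enthalpy and four-velocity
of $\Phi_{\beta(a)}$ at $Y_a(y)$. We may assume that $C_m\delta_m\to0$. This
has three consequences.

First, $h\ge\hh/C_m\ge m$ on $I_m$ if $L_{m-1}$ is large. Hence $n\to\infty$ at
$O$.

Second, by Proposition \ref{prop:profile}(d), the flow lines of $\Phi_\beta$
near the axis satisfy
\[
\frac{dy}{ds}=-\Big(1-\frac\beta{3\eta^2}\Big)y+O(z^3),\qquad
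1-\frac\beta{3\eta^2}>\frac13 .
\]
Choose decreasing radii $z_m<1/4$ such that, for $m\le a\le m+1$ and
$z\le z_m$, the profile has $y\cdot dy/ds\le-z^2/4$ and $|\mb v|\le1/m$. If
$\delta_m$ is small in terms of $z_m$, the flow lines of our solution cross the
cylinder $z=z_m$ inward as $s$ increases through $I_m$. Thus the flow line
through $(s_N,0)$ stays in $z\le z_m$ on $I_m$, for every $m<N$. A
subsequential limit as $N\to\infty$ is a flow line that ends at $O$, and along
it $\Lambda(a)^{-1}u\to\p_t$.

Third, if $\mb V\equiv0$, the solution is spherically symmetric, by uniqueness
for \eqref{cut}. The curve $z=z_*(a(s))$ in the $(t,r)$ plane lies in $t<0$ and
tends to $O$. By Proposition \ref{prop:profile}(c), $|\mb v|\to1$ along it.

It remains to join this solution to a quiet state, with any density
$\bar n=n(\bar h)$, $\bar h>h_0$. Let $r_1=r_0/4$. Choose smooth functions
$\phi_0$ and $h_1>h_0$ on $\RR^3$ that agree with $\phi(0,\cdot)$ and
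$h(0,\cdot)$ for $r_1/2\le r\le2r_1$, and that equal $0$ and $\bar h$ for
$r\ge3r_1$. Take them radial if $\mb V\equiv0$. Solve \eqref{pot} backward, for
a short time $T<r_1/4$, from the data
\[
\phi=\phi_0,\qquad \p_t\phi=-(h_1^2+|\nabla\phi_0|^2)^{1/2}\qquad\text{at }t=0 .
\]
By finite speed of propagation, the new solution is quiet for $r\ge r_0$ and
agrees with the old one near $r=r_1$. We use the old solution for $r\le r_1$
and the new one for $r\ge r_1$. This completes the proof of the following
theorem.

\begin{theorem}\label{thm:fluid}
Assume {\bf(A1)} and {\bf(A2)}. Let $\bar n$ be any background density. Let
$\mb V(a)$, $a\ge5$, be any smooth curve in the open unit ball of $\RR^3$, with
four-velocity $U(a)$. Then there are $T>0$ and an irrotational solution of
\eqref{euler} that is $C^\infty$ on $([-T,0]\times\RR^3)\setminus\{O\}$, has
$n=\bar n$ and $\mb v=0$ outside a fixed ball, and has the following
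properties.
\begin{itemize}
\item[\rm(a)] $n(t,\mb x)\to\infty$ as $(t,\mb x)\to O$.
\item[\rm(b)] There are a flow line $\mb x(t)$ ending at $O$ and a continuous
nondecreasing function $a(t)\to\infty$ such that $g(u,U(a(t)))\to-1$ along the
flow line as $t\uparrow0$. In particular
\[
|\mb v(t,\mb x(t))-\mb V(a(t))|\to0 .
\]
\item[\rm(c)] If $\mb V\equiv0$, the solution is spherically symmetric, and
$\max_{\mb x}|\mb v(t,\mb x)|\to1$ as $t\uparrow0$.
\end{itemize}
\end{theorem}

\begin{remark}
With $\mb V(a)=(\tanh a,0,0)$, a fluid particle reaches the speed of light in
finite time, and the flow is smooth everywhere until then. If $\mb V$ is dense
in the ball, every vector of length at most $1$ is a limit point of the
velocity of one and the same particle. Thus implosions from smooth data need
not converge to any self-similar profile.
\end{remark}

\begin{remark}
These solutions are special. We do not claim that they are stable forward in
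time, and \cite{CRS} suggests that they are not. The proof also gives no rate
for the growth of the Lorentz factor.
\end{remark}

\section{Relativistic Euler--Maxwell with an Ion Background}

Now let the fluid be charged, and let it move through fixed ions of constant
density $\bar n$. This is the relativistic form of the plasma model in
\cite{GT}. In units in which the charge is $1$, the equations for the fluid and
the electromagnetic field $F$ are
\begin{equation}\label{em}
\begin{aligned}
\p_\mu(nu^\mu)&=0, & u^\mu\p_\mu(hu_\nu)+\p_\nu h&=F_{\nu\mu}u^\mu,\\
dF&=0, & \p_\nu F^{\mu\nu}&=nu^\mu-\bar n\delta^\mu_0 .
\end{aligned}
\end{equation}
We write $\mb E$ and $\mb B$ for the electric and magnetic parts of $F$. The
second equation holds identically if $hu_\mu dx^\mu=d\phi-A$ with $dA=F$.

In spherical symmetry $\mb B=0$ and $F=E\,dr\wedge dt$. Maxwell's equations
then reduce to
\begin{equation}\label{gauss}
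E=\frac{\mathcal M}{r^2}-\frac{\bar nr}3,\qquad
d\mathcal M=r^2n\,(u^0dr-u^rdt),\qquad \mathcal M|_{r=0}=0 .
\end{equation}
Here $4\pi\mathcal M$ is the number of enclosed particles.

\begin{remark}
In plasma models of this type, small irrotational disturbances remain smooth
for all time \cite{G,GIP}. In the kinetic model, the relativistic
Vlasov--Maxwell system, a singularity would require particles approaching the
speed of light \cite{GlS}. A recent preprint \cite{O} rules out singularities
for the one-species system, for data of any size. The fluid model behaves
differently.
\end{remark}

\begin{theorem}\label{thm:plasma}
Assume {\bf(A1)} and {\bf(A2)}, and let $\bar n$ be any background density.
There are $T>0$ and a spherically symmetric solution of \eqref{em} with the
following properties.
\begin{itemize}
\item[\rm(a)] It is $C^\infty$ on $([-T,0]\times\RR^3)\setminus\{O\}$. Outside a
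fixed ball, $n=\bar n$, $\mb v=0$ and $F=0$.
\item[\rm(b)] $n\to\infty$ as $(t,\mb x)\to O$, and
$\max_{\mb x}|\mb v(t,\mb x)|\to1$ as $t\uparrow0$.
\item[\rm(c)] $\max_{\mb x}|\mb E(t,\mb x)|\to\infty$ as $t\uparrow0$.
\end{itemize}
\end{theorem}

\begin{proof}
(a) We use the construction of Section 2 with $\mb V\equiv0$, and find $\hat A$
as a fixed point. Constants may now depend on $\bar n$ as well. By {\bf(A2)},
$n(h)=h^{\eta^{-2}+o(1)}$ as $h\to\infty$. Since
$\beta_*(\eta^{-2}-1)=2-2\eta$ and $\beta(5)>\eta^2$, estimate \eqref{amp} gives
\begin{equation}\label{coupling}
\frac{e^{2s}n(\hh)}{\hh}\le Ce^{\eta s},\qquad\quad
e^sn(\hh)\to\infty\ \text{ as }s\to-\infty .
\end{equation}
Both statements are uniform in the choice of the $L_m$. The first will make the
electric force a small perturbation, and the second will make the field
unbounded.

Fix $N$. Let $\hat A$ be spherically symmetric and as in Proposition
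\ref{prop:drift}, and let $\psi$ solve \eqref{cut}. Put
\[
\mathfrak n(s)=e^{3s}n(\hh),\qquad
J^\mu=|\det\hat g|^{1/2}\,\frac{n(\hh\hat h)}{n(\hh)}\,\frac{w^\mu}{\hat h},
\qquad J=(J^s,\mb J).
\]
For $z\le1/2$ we have $\p_\mu(\mathfrak nJ^\mu)=0$. Let $\mb M(s,y)$ be the smooth
radial vector field with $\mathrm{div}_y\mb M=J^s$. A smooth radial field is
determined by its divergence, so
\[
\p_s(\mathfrak n\mb M)=-\mathfrak n\mb J\qquad(z\le1/2).
\]
Hence $\mathcal M=-\mathfrak n\,z\,y\cdot\mb M$ satisfies the last two equations
of \eqref{gauss}. The minus sign appears because $s$ decreases along the flow.

On $z\le1/3$ we have $\|\mb M\|_j\le C_{j,m}\|J\|_{j-1}$ for $s\in I_m$. Indeed,
derivatives that include one in $y$ are controlled by the elliptic system
$\mathrm{div}\,\mb M=J^s$, $\mathrm{curl}\,\mb M=0$. Pure $s$-derivatives are
controlled by the last display, since the derivatives of $\log\mathfrak n$ are
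bounded by {\bf(A2)}.

We have $r=e^sRz$ and $dr\wedge dt=e^{2s}\mathcal J\,dz\wedge ds$, where
$\mathcal J$ is smooth and radial, with derivatives of order $j$ bounded by
$C_{j,m}$ on $I_m$. The field given by \eqref{gauss} is therefore
\[
F=e^s\hh\;\mb K\cdot dy\wedge ds,\qquad
\mb K=-\frac{e^{2s}\mathcal J}{\hh}
\Big(\frac{n(\hh)}{R^2}\mb M+\frac{\bar nR}3\,y\Big).
\]
Write $\mb K=\nabla_y\Pi$, with $\Pi$ of mean zero on $z\le1/3$. Let
$\zeta_1(z)$ be a cutoff supported in $z<1/3$ and equal to $1$ for $z\le1/4$,
and define
\[
\mathcal T\hat A=\zeta_1\Pi\,ds .
\]
If $\mathcal T\hat A=\hat A$, then $dA=F$ for $z\le1/4$, and \eqref{em} holds
there.

By \eqref{coupling} and Poincar\'e's inequality,
\begin{equation}\label{TA}
\|\mathcal T\hat A(s)\|_j\le C_{j,m}\,e^{\eta s}\big(1+\|J(s)\|_{j-1}\big)
\qquad(s\in I_m).
\end{equation}
By \eqref{Asmall} and \eqref{small}, $\|J\|_{m-1}\le C_m$ on $I_m$. So
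$\mathcal T\hat A$ again satisfies \eqref{Asmall}, provided each $L_{m-1}$ is
large enough.

With the $L_m$ now fixed, \eqref{TA} and \eqref{tame} give
\[
\|\mathcal T\hat A(s)\|_j\le M_j\Big(1+\int_{\bar s_j}^s\|\hat A\|_j\Big)
\qquad(j\ge6,\ s\ge\bar s_j),
\]
where $M_j$ depends on the same quantities as $D_j$. Here we used that
$\|J\|_{j-1}$ is at most linear in $\|\psi\|_j$ once the lower norms are
bounded. We can thus choose $M_6,M_7,\dots$ in succession so that $\mathcal T$
also preserves the conditions
\begin{equation}\label{Abig}
\|\hat A(s)\|_j\le M_je^{M_j(s-\bar s_j)}\qquad(j\ge6,\ s\ge\bar s_j).
\end{equation}
Each $M_j$ is independent of $N$ for $N>j$.

The spherically symmetric one-forms on $[s_N,s_5]\times B$ that are supported in
$z\le1/3$ and satisfy \eqref{Asmall} and \eqref{Abig} form a compact convex
subset of $C^\infty$. The map $\mathcal T$ is continuous on this set, by the
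bounds of Proposition \ref{prop:drift} and uniqueness for \eqref{cut}. It has a
fixed point by the Schauder--Tychonoff theorem. Letting $N\to\infty$ along a
subsequence, as before, we obtain a smooth solution of \eqref{em} in a
neighborhood of $\mathcal U$.

To join it to the quiet state, keep its data at $t=0$ on $r_1/2\le r\le2r_1$,
and extend them inward in any smooth radial way. Extend $n$ and $\mb v$ outward
so that $n=\bar n$ and $\mb v=0$ for large $r$, and define $E$ there by
$\p_r(r^2E)=r^2(nu^0-\bar n)$. Densities slightly above and slightly below
$\bar n$ are admissible. By adjusting $n$ on a sufficiently wide shell, we can
therefore arrange that $E=0$ for large $r$.

The evolution equations in \eqref{em} form a symmetric hyperbolic system with
speeds at most $1$. They preserve spherical symmetry, and they preserve the
constraint $\nabla\cdot\mb E=nu^0-\bar n$ at each point $\mb x$. We solve them
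backward for a short time and glue along $r=r_1$, as in Section 2.

(b) The solution satisfies \eqref{Asmall} and \eqref{small} on every $I_m$. The
proofs of parts (a) and (c) of Theorem \ref{thm:fluid} therefore apply without
change.

(c) On $I_m$ we have $-J^s\ge1/C_m$. Along the curve $z=z_*(a(s))$, formula
\eqref{gauss} then gives
\[
E\ge\frac{e^sn(\hh)}{C_m}-\frac{\bar nr}3 .
\]
By \eqref{coupling}, the first term is at least $m$ on $I_m$ if $L_{m-1}$ was
chosen large enough. The curve lies in $t<0$ and tends to $O$, so (c) follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCG} T.~Buckmaster, G.~Cao-Labora and J.~G\'omez-Serrano,
\emph{Smooth imploding solutions for 3D compressible fluids}, Forum Math. Pi
\textbf{13} (2025).

\bibitem{BC} T.~Buckmaster and J.~Chen, \emph{Blowup for the defocusing septic
complex-valued nonlinear wave equation in $\RR^{4+1}$}, arXiv:2410.15619.

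\bibitem{C} D.~Christodoulou, \emph{The Formation of Shocks in 3-Dimensional
Fluids}, European Mathematical Society, 2007.

\bibitem{CRS} S.~Cicortas, I.~Rodnianski and E.~Sandine, \emph{Instability of
self-similar implosions for the compressible Euler equations},
arXiv:2611.07762.

\bibitem{DHR} M.~Dafermos, G.~Holzegel and I.~Rodnianski, \emph{A scattering
theory construction of dynamical vacuum black holes}, J. Differential Geom.
\textbf{126} (2024).

\bibitem{DR} M.~Dafermos and I.~Rodnianski, \emph{Lectures on black holes and
linear waves}, Clay Math. Proc. \textbf{17} (2013), 97--205.

\bibitem{GlS} R.~Glassey and W.~Strauss, \emph{Singularity formation in a
collisionless plasma could occur only at high velocities}, Arch. Rational
Mech. Anal. \textbf{92} (1986), 59--90.

\bibitem{GrS} P.~Gremaud and Y.~Sun, \emph{Numerical study of singularity
formation in relativistic Euler flows}, Commun. Comput. Phys. \textbf{16}
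(2014), 348--364.

\bibitem{G} Y.~Guo, \emph{Smooth irrotational flows in the large to the
Euler--Poisson system in $\RR^{3+1}$}, Comm. Math. Phys. \textbf{195} (1998),
249--265.

\bibitem{GIP} Y.~Guo, A.~Ionescu and B.~Pausader, \emph{The Euler--Maxwell
two-fluid system in 3D}, arXiv:1303.1060.

\bibitem{GT} Y.~Guo and A.~S.~Tahvildar-Zadeh, \emph{Formation of singularities
in relativistic fluid dynamics and in spherically symmetric plasma dynamics},
Contemp. Math. \textbf{238} (1999), 151--161.

\bibitem{JT} H.~K.~Jenssen and C.~Tsikkou, \emph{Amplitude blowup in radial
isentropic Euler flow}, SIAM J. Appl. Math. \textbf{80} (2020).

\bibitem{M} A.~Majda, \emph{Compressible Fluid Flow and Systems of Conservation
Laws in Several Space Variables}, Springer, 1984.

\bibitem{MRRS} F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel, \emph{On
the implosion of a compressible fluid I, II}, Ann. of Math. \textbf{196}
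(2022), 567--778 and 779--889.

\bibitem{O} OpenAI, \emph{Global classical solutions of the three-dimensional
relativistic Vlasov--Maxwell system}, preprint, September 2026,
github.com/openai/math.

\bibitem{PS} R.~Pan and J.~Smoller, \emph{Blowup of smooth solutions for
relativistic Euler equations}, Comm. Math. Phys. \textbf{262} (2006), 729--755.

\bibitem{PY} P.~Pol\'a\v cik and E.~Yanagida, \emph{On bounded and unbounded
global solutions of a supercritical semilinear heat equation}, Math. Ann.
\textbf{327} (2003), 745--771.

\bibitem{SWZ} F.~Shao, D.~Wei and Z.~Zhang, \emph{Self-similar imploding
solutions of the relativistic Euler equations}, arXiv:2403.11471.

\bibitem{S} T.~C.~Sideris, \emph{Formation of singularities in
three-dimensional compressible fluids}, Comm. Math. Phys. \textbf{101} (1985),
475--485.

\end{thebibliography}

\end{document}
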